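# Bulk universality for sample covariance matrices under a polynomial Bai–Zhou condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Marchenko–Pastur law holds as soon as quadratic forms in the data vector obey a law of large numbers. We prove that if this law of large numbers holds with any polynomial rate, in every $L^p$, then the bulk eigenvalue statistics at fixed energy are those of the GOE. No other assumption is made on the dependence between coordinates. We also prove a local law down to the optimal scale, delocalization of eigenvectors, and normality of principal component scores. The results cover log-concave data, tensor product data, and data with missing entries and non-diagonal covariance.

## 1. Introduction

### 1.1 Setting

Let $x_1,\dots,x_n$ be independent copies of a random vector $x\in\mathbb R^d$ with $\mathbb E xx^T=\Sigma$. Let $A$ be a deterministic real symmetric matrix, and put
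$$H=A+\frac1n\sum_{k=1}^n x_kx_k^T .$$
For a fixed $\tau>0$ we assume $\tau\le d/n\le\tau^{-1}$, $\tau I\le\Sigma\le\tau^{-1}I$ and $\|A\|\le\tau^{-1}$. The only further assumption on $x$ is this.

**Condition (Q).** There are $\delta\in(0,1/2]$ and constants $C_p$ such that, for all $p\ge1$ and all deterministic matrices $X$,
$$\|x^TXx-\operatorname{tr}\Sigma X\|_{L^p}\le C_p\,n^{1-\delta}\|X\|.$$
Here $\|X\|$ is the operator norm.

We call $E=E_n\in[-\tau^{-1},\tau^{-1}]$ a *bulk energy* if the Marchenko–Pastur equation
$$\frac1b=1+\frac1n\operatorname{tr}\Sigma(A+b\Sigma-E)^{-1}\tag{1}$$
has a solution with $\operatorname{Im}b\le-\tau$. The density of states at $E$ is then
$$\varrho=\frac1{\pi d}\operatorname{Im}\operatorname{tr}(A+b\Sigma-E)^{-1}.$$
For $A=0$ and $\Sigma=I$, the bulk energies are the points of the Marchenko–Pastur interval that are bounded away from its endpoints.

### 1.2 Previous results

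Jurczak and Rohde [JR] found the global spectrum of the sample covariance matrix with missing observations, for a diagonal population covariance. They reduced it to a matrix of the form $H$ and derived (1). They also noted that a non-diagonal covariance leads outside the usual model, in which $x$ is a linear image of independent variables.

*Global scale.* Bai and Zhou [BZ] proved the Marchenko–Pastur law under the analogue of (Q) with $p=2$ and rate $o(n)$. Yaskov [Y] showed that, for isotropic vectors, such a law of large numbers is necessary and sufficient for the Marchenko–Pastur law to hold for all projections of $x$.

*Bulk universality* is known for data matrices with independent entries [TV, ESYY, PY]. Among Wigner-type matrices it is also known for sparse entries [HLY] and for entries with decaying correlations [EKS].

*General dependent coordinates.* The existing local theory assumes concentration at the optimal Gaussian rate,
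$$|x^TXx-\operatorname{tr}\Sigma X|\le n^{o(1)}\|X\|_F\quad\text{with very high probability.}\tag{2}$$
Under (2), the optimal averaged and anisotropic local laws were proved by Fan, Ma, Paquette and Wang [FMPW] and by Ma and Misiakiewicz [MM]. Under a moment form of (2), Chen and Lyu [CL] proved the Tracy–Widom law at the top edge, extending Bao and Xu [BX].

To my knowledge, bulk universality was open under (2), even for isotropic log-concave vectors. Moreover, (2) corresponds to the endpoint $\delta=1/2$ of (Q) and fails in several natural models. For tensor data, the results I know of concern the global scale [AHH, Ly, BVZ].

### 1.3 Results

Throughout we assume (Q), and $E$ is a bulk energy. We write $\mathrm{Sine}_1$ for the bulk limit of the GOE, normalized to intensity $1/\pi$.

**Theorem 1 (bulk universality).** The point process $\sum_i\delta_{\pi d\varrho(\lambda_i(H)-E)}$ converges in distribution to $\mathrm{Sine}_1$. Its correlation measures of every order converge vaguely to those of $\mathrm{Sine}_1$.

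We write $X\prec Y$ if $\mathbb P(|X|>n^\epsilon Y)\le n^{-D}$ for all $\epsilon,D>0$ and all large $n$.

**Theorem 2 (local law and delocalization).** There is $\kappa=\kappa(\tau,\delta)>0$ with the following property. For every $\epsilon>0$, all deterministic unit vectors $u,v$, and $n^{-1+\epsilon}\le\eta\le n^{-\kappa}$,
$$u^T\big[(H-E-\mathrm i\eta\Sigma)^{-1}-(A+b\Sigma-E)^{-1}\big]v\prec(n\eta)^{-1/2}+n^{-\kappa}.$$
Every unit eigenvector $w$ of $H$ with eigenvalue within $1/n$ of $E$ satisfies $v\cdot w\prec n^{-1/2}$. Both bounds are uniform in $E$.

**Theorem 3 (Gaussian scores).** Fix $p\in\mathbb N$ and $R>0$, and let $\xi\sim N(0,1)$. Consider the eigenvectors $w$ of $H$ with eigenvalue within $R/n$ of $E$, normalized by $w^T\Sigma w=1$. Uniformly over them, in probability,
$$\mathbb E_x(x\cdot w)^p-\mathbb E\xi^p\to0,\qquad \frac1n\sum_{k=1}^n(x_k\cdot w)^p-|b|^p\,\mathbb E\xi^p\to0 ,$$
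where $\mathbb E_x$ averages over a new sample.

**Examples.** Condition (Q) holds in each of the following cases. Cases (b)–(d) are verified in Section 6.

(a) Vectors satisfying (2) whose norm has polynomially bounded moments. This includes all centered log-concave vectors [BX], and the deep random feature and spin glass models of [MM].

(b) Tensor products of a fixed number of independent isotropic vectors, each of dimension at least $n^c$ and each satisfying (Q) in its own dimension.

(c) The vector of all multilinear monomials of a fixed degree in independent signs.

(d) *Missing observations.* Let $y$ satisfy (Q), with $\tau I\le T=\mathbb Eyy^T\le\tau^{-1}I$, and let its coordinates have bounded moments of all orders. Observe coordinate $i$ independently with probability $p_i\in[p_*,p_*/\tau]$, where $p_*\ge n^{-1+\tau}$, and let $\varepsilon_i$ be the indicator of observation. Put
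$$\tilde y_i=\varepsilon_iy_i/p_i,\qquad S=\operatorname{diag}\big((p_i^{-1}-1)T_{ii}\big).$$
The theorems apply with $x=\sqrt{p_*}\,\tilde y$ and $A=-p_*S$. Then $H/p_*=n^{-1}\sum_k\tilde y_k\tilde y_k^T-S$ is the matrix to which [JR] reduce their estimator. Here $T$ need not be diagonal, and the probabilities may tend to zero.

Theorem 1 is false for $\delta=0$. Let $x$ equal $\sqrt2(g,0)$ or $\sqrt2(0,g)$ with equal probability, where $g$ is standard Gaussian in $\mathbb R^{d/2}$, and let $A=0$. The Marchenko–Pastur law holds, but $H$ has two conditionally independent blocks, whose eigenvalues do not repel.

We do not treat spectral edges. In (d) we do not treat the normalization by random pair counts, since the reduction in [JR] is only global.

### 1.4 Method

Section 3 adds the samples one at a time while moving the spectral parameter along a characteristic. Adding samples in this way goes back to [MP] and [SV], and characteristics were used for local laws in, for example, [SW]. The new point is that (Q) implies a spectral gap which the flow preserves at all scales.

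Section 4 shows that a sample looks Gaussian to the eigenvectors near $E$, whether or not it was used to build $H$. For Wigner matrices, normality of eigenvector projections was proved by a different method in [BY].

Section 5 compares the spectra before and after the last sample is added, and obtains the loop equations. Rank-one transitions of this kind are known to preserve $\mathrm{Sine}_\beta$ [NV]. A theorem of Bourgade and Huang then identifies the limit.

## 2. Preliminaries

Constants $c,C$ do not depend on $n$, and $L=(\log n)^2$. "With very high probability" means with probability at least $1-n^{-D}$ for every $D$ and large $n$. All variables to which we apply $\prec$ have polynomially bounded moments, so these bounds may be used inside conditional expectations.

We write $X_{uv}=u^TXv$ and $|X|=(X^*X)^{1/2}$. Inequalities between Hermitian matrices refer to the semidefinite order.

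### 2.1 Two cited results

**Matrix Freedman inequality** [T]. Let $Y_j$ be a martingale of complex matrices of size at most $n^C$, with $Y_0=0$ and increments $\|\Delta_j\|\le B_0$. Fix $V>0$. With very high probability, $\|Y_j\|\le L(\sqrt V+B_0)$ at every time at which the predictable sums of $\Delta\Delta^*$ and of $\Delta^*\Delta$ have norm at most $V$.

A Nevanlinna function is a holomorphic map from $\mathbb C_+$ to its closure, extended by $s(\bar w)=\overline{s(w)}$. It is *particle-generated* if its representing measure is a locally finite sum of unit point masses, with repetitions allowed.

**Characterization of $\mathrm{Sine}_1$** [BH, Theorem 1.5 with $\beta=1$]. Let $s$ be a random particle-generated Nevanlinna function whose values have finite moments of all orders. Suppose that for all $l\ge0$ and all nonreal $w,w_1,\dots,w_l$,
$$\mathbb E\Big[\big(1+s(w)^2+s'(w)\big)\prod_{j=1}^l s(w_j)+2\sum_{j=1}^l\Big(\partial_{w_j}\frac{s(w)-s(w_j)}{w-w_j}\Big)\prod_{k\ne j}s(w_k)\Big]=0.\tag{3}$$
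Then the poles of $s$ form a $\mathrm{Sine}_1$ process.

### 2.2 Whitening

Put $a_k=n^{-1/2}\Sigma^{-1/2}x_k$, and let $a$ be a generic copy, so that $\mathbb Eaa^T=I/n$. Define
$$B=\Sigma^{-1/2}(A-E)\Sigma^{-1/2},\qquad K_j=B+\sum_{k\le j}a_ka_k^T,\qquad G_j(z)=(K_j-z)^{-1}.$$
Then $H-E=\Sigma^{1/2}K_n\Sigma^{1/2}$. For deterministic $X$ and $u$, condition (Q) gives
$$X_{aa}-n^{-1}\operatorname{tr}X\prec n^{-\delta}\|X\|,\qquad u\cdot a\prec n^{-\delta/2}|u|.\tag{4}$$

For $\omega\in\mathbb C_+$ let
$$M_\omega=(B-\omega)^{-1},\qquad m_\omega=n^{-1}\operatorname{tr}M_\omega,\qquad b_\omega=(1+m_\omega)^{-1}.$$
By (1), $b_\omega=b$ at $\omega_0=-b$. Write $M,m$ for the values at $\omega_0$, and put $\alpha=\operatorname{Im}m$.

The identity $b+n^{-1}\operatorname{tr}b(B+b)^{-1}=1$ shows that $|b|\le C$. Hence on the disc $\Omega=\{|\omega-\omega_0|\le\tau/2\}$ we have $\|M_\omega\|+|b_\omega|\le C$, $\operatorname{Im}m_\omega\ge c$ and $\operatorname{Im}b_\omega\le-c$.

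The imaginary part of (1) gives $n^{-1}\operatorname{tr}|bM|^2=1$. Since $bm=1-b$,
$$\operatorname{Re}\partial_\omega(\omega+b_\omega)\big|_{\omega_0}=\frac2n\operatorname{tr}\big(\operatorname{Im}(bM)\big)^2\ge\frac{2n}d\big(\operatorname{Im}(bm)\big)^2\ge2\tau^3 .$$
By the inverse function theorem there is $c_0>0$ such that, for $|z|,|t-1|\le2c_0$, the equation $\omega+tb_\omega=z$ has a solution $\omega_t(z)\in\Omega$. This solution is $C$-Lipschitz in $(t,z)$, and $\omega_1(0)=\omega_0$. Put $M(z)=M_{\omega_1(z)}$.

For the resolvent of any real symmetric matrix, and any $\eta,\eta_1>0$,
$$|G(t+\mathrm i\eta)|\le\eta_1^{-1}I+5\sum_{l\ge0:\,2^l\eta\le\eta_1}\operatorname{Im}G(t+\mathrm i2^l\eta).\tag{5}$$
This is checked one eigenvalue at a time.

### 2.3 The spectral gap

Let $\mathcal K$ be the covariance operator of $a\otimes a$. On matrices it acts by $\mathcal KX=\mathbb E[(X_{aa}-\mathbb EX_{aa})aa^T]$. For a real symmetric $X$ and a unit vector $u$, Hölder's inequality gives
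$$|(\mathcal KX)_{uu}|\le C_pn^{-\delta}\|X\|\,\|(u\cdot a)^2\|_{p/(p-1)}\le C_pn^{-1-\delta+2/p}\|X\| .$$
The last step interpolates between $\|(u\cdot a)^2\|_1=1/n$ and $\|(u\cdot a)^2\|_2\le C$. Take $X$ to be a top eigenvector of $\mathcal K$. After decreasing $\delta$, we obtain $\|\mathcal K\|\le n^{-1-\delta}$.

Define the positive linear map
$$\Phi(X)=n\,\mathcal K^{1/2}(X\otimes I)\mathcal K^{1/2},\qquad\text{so that}\quad\|\Phi(X)\|\le n^{-\delta}\|X\|.$$
If $X,Y,W$ are functions of one real symmetric matrix and $|X|,|Y|\le W$, then
$$\|\mathcal K^{1/2}(X\otimes Y)\mathcal K^{1/2}\|\le\|\mathcal K^{1/2}(W\otimes W)\mathcal K^{1/2}\|\le n^{-1}\|W\|\,\|\Phi(W)\|.\tag{6}$$

## 3. The local law

**Proposition 4.** There is $\kappa\in(0,\delta/12]$ such that the following holds for every $\epsilon>0$. Uniformly in $n-\sqrt n\le J\le n$, in $|z|\le c_0$ with $\eta=\operatorname{Im}z\ge n^{-1+\epsilon}$, and in deterministic real unit vectors $u_0,v_0$,
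$$(G_J(z)-M(z))_{u_0v_0}\prec\Psi,\qquad\|\Phi(|G_J(z)|)\|\prec\Psi^2,\qquad\text{where }\Psi=n^{-\kappa}+(n\eta)^{-1/2}.$$

Theorem 2 follows. Its first claim holds because $M(z)=M+O(|z|)$. For the second, put $z=\mathrm i\eta$ with $\eta=n^{-1+\epsilon}$, $y=\Sigma^{1/2}w$ and $v'=\Sigma^{-1/2}v$. Then
$$|v\cdot w|\le|G_n(z)v'|\,|(K_n-z)y|\prec\eta^{-1/2}\cdot\eta .$$

We now prove the proposition. Put $\eta_0=n^{-\kappa}$; the value of $\kappa$ is chosen in Step 2.

### Step 0. A finite population

Extend the sample to $N=n^{200}$ independent copies. Let $\mathcal X_j=\{a_{j+1},\dots,a_N\}$ and $\mathcal V_j=\mathcal X_j\cup\{u_0,v_0\}$. Let $\mathcal F_j$ be generated by $a_1,\dots,a_j$ and the unordered multiset $\mathcal X_0$. Given $\mathcal F_j$, the vector $a_{j+1}$ is uniform on $\mathcal X_j$. This lets us control every possible next sample by a union bound.

By (4), a net in $\Omega$, and Rosenthal's inequality, $\mathcal X_0$ has the following properties with very high probability.

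- For all $a\in\mathcal X_0$, $u\in\mathcal V_0\setminus\{a\}$ and $\omega\in\Omega$, we have $|a|\le C$ and $|(M_\omega)_{aa}-m_\omega|+|(M_\omega)_{ua}|\le n^{-\delta/3}$.
- Its second and fourth moment tensors are within $n^{-90}$ of those of $a$, in Frobenius norm.

Condition on such an $\mathcal X_0$. In this section $\mathbb E_a$ and $\mathbb E_x$ denote averages over $\mathcal X_j$.

All resolvents below have norm at most $n$. So replacing the empirical moments by the true ones, or dropping a few points from an average, causes errors $O(n^{-20})$. We absorb these without mention. A martingale attached to vectors $u,v\in\mathcal V_0$ is stopped when one of them is drawn, and that draw is omitted from its increments.

### Step 1. Adding one sample

In this section only, $M,m,b$ denote the values at whichever $\omega\in\Omega$ is under discussion. Consider a path with $z_{j+1}=z_j+b/n$. The numbers $r=r_j=n\operatorname{Im}z_j$ decrease by at least $c$ per step, and they will always be at least a positive power of $n$. Write
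$$G_j=G_j(z_j),\qquad R=G_j(z_{j+1}),\qquad a=a_{j+1},\qquad\beta=(1+R_{aa})^{-1}.$$
The Sherman–Morrison formula and the resolvent identity give
$$G_{j+1}-G_j=-\beta Raa^TR+\frac bnG_jR,\tag{7}$$
$$\mathbb E_a(G_{j+1}-G_j)=-\mathbb E_a(\beta-b)Raa^TR-\frac{b^2}{n^2}RG_jR.\tag{8}$$

Suppose that
$$\Lambda_j:=\max_{u,v\in\mathcal V_j}|(G_j-M)_{uv}|\le\psi,\qquad\text{where } n^{-\delta/3}+1/r\le\psi=o(1).$$
We have $|R|\le2|G_j|$, and the Ward identity gives $|G_ju|^2=\operatorname{Im}(G_j)_{uu}/\operatorname{Im}z_j\le Cn/r$. Hence $(R-G_j)_{uv}=O(1/r)$ for $u,v\in\mathcal V_j$, and
$$\mathbb E_a|R_{ua}|^2\le\frac Cr,\qquad|R_{ua}|\le C\psi\ \ (a\ne u),\qquad|\beta-b|\le C\Big(\Lambda_j+n^{-\delta/3}+\frac1r\Big).\tag{9}$$
For $u,v\in\mathcal V_{j+1}$ we obtain
$$(G_{j+1}-G_j)_{uv}=\xi_j-\mathbb E_a(\beta-b)R_{ua}R_{av}+O(r^{-2}).\tag{10}$$
Here $\xi_j$ is a martingale difference. It is bounded by $C\psi^2$, and its conditional variance is at most $C\max_{u\in\mathcal V_j}\mathbb E_a|R_{ua}|^4$.

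### Step 2. Large scales

Start at $z_0=\omega$, so that $G_0=M$. Run the path while $j\le n$ and $\operatorname{Im}z_j\ge c\eta_0$. Take $\psi=n^{-\delta/6}$ and stop when $\Lambda_j>\psi$. Before stopping,
$$\mathbb E_a|R_{ua}|^4\le Cr^{-2}+\|\mathcal K\||Ru|^4\le Cn^{1-\delta}r^{-2}.$$
The sum over $j$ is at most $Cn^{-\delta}/\eta_0\le Cn^{-2\delta/3}$. By Freedman's inequality, (9) and (10), up to and including the stopping time,
$$\Lambda_k\le CLn^{-\delta/3}+C\sum_{j<k}\Lambda_j/r_j .$$
Gronwall's inequality gives $\Lambda_k\le CLn^{-\delta/3}\eta_0^{-C_1}$, where $C_1$ depends only on $\tau$.

Set $\kappa=\delta/(12C_1+12)$. The last bound is then smaller than $\psi$, so the process is never stopped, and $\Lambda_k\le\eta_0$ throughout. A net makes this simultaneous in $\omega$.

Taking $\omega=\omega_{J/n}(z)$ proves the first claim of the proposition for $\eta\ge\eta_0$. The second claim holds there because $n^{-\delta}/\eta_0\le\eta_0^2$.

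### Step 3. Small scales

Fix the target point $z_*=E_*+\mathrm i\eta_*$ with $\eta_*\le\eta_0$. Take $\omega=\omega_1(z_*)$, and let $\Psi$ be the value at $z_*$. Put $\psi=n^\vartheta\Psi$, where $\vartheta>0$ is arbitrary but small enough that $\psi^3\le\Psi^2$.

For $j_0=J-\lceil n\eta_0\rceil\le j\le J$ define
$$\mathcal D_j=\Big\{E_*+\mathrm i\eta-\frac{J-j}n\zeta:\ \eta_*\le\eta\le\eta_0,\ |\zeta-b|\le\frac{|\operatorname{Im}b|}2\Big\}.$$
These domains have two properties that we need.

- If $z\in\mathcal D_k$ and $j<k$, then $\mathcal D_j$ contains the disc with center $z_j=z-(k-j)b/n$ and radius $c(k-j)/n$.
- With each of its points, $\mathcal D_j$ contains the vertical segment above it up to height $\eta_0$.

Let $j^*$ be the first $j\ge j_0$ at which one of the bounds
$$\sup_{z\in\mathcal D_j}\max_{u,v\in\mathcal V_j}|(G_j(z)-M)_{uv}|\le\psi,\qquad\sup_{z\in\mathcal D_j}\|\Phi(G_j(z))\|\le L^3\psi^2\tag{11}$$
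fails, and put $j^*=J$ if there is none. At time $j_0$ the two left sides are $O(\eta_0)$ and $O(\eta_0^2)$, by Step 2 and the Lipschitz bound on $\omega_t(z)$.

We show that (11) holds at time $j^*$ with very high probability. This forces $j^*=J$, and with (5) it proves the proposition.

For $k\le j^*$ and $z\in\mathcal D_k$, follow the path $z_j$, $j_0\le j\le k$. We apply Freedman's inequality to martingales stopped at $j^*$, simultaneously for all $k$, all test vectors, and all $z$ in a fine polynomial grid. All quantities are $n^C$-Lipschitz in $z$, so the resulting bounds hold for all $z$.

For $j<j^*$, (5) and (11) give $\|\Phi(|R|)\|\le L^4\psi^2$. Consider the operators on $L^2(\mathcal X_j)$ with kernels
$$\Gamma(x,a)=|R_{xa}|^2,\qquad\mathcal T(x,a)=(R_{xa})^2.$$
Let $\Pi$ be the projection onto mean-zero functions. On those functions, the map $f\mapsto\mathbb E_af(a)\,a\otimes a$ is $\mathcal K^{1/2}$ times a contraction. So (6) gives
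$$\|\Pi\Gamma\Pi\|+\|\Pi\mathcal T\Pi\|\le CL^4\psi^2/r\le\psi/r.\tag{12}$$

**(a) The gap persists.** Define $V_fy=\sqrt n\,\mathcal K^{1/2}(f\otimes y)$, so that $\Phi(ff^T)=V_fV_{\bar f}^*$. For $f=Ra$, (9) gives
$$|V_fy|^2\le n\,\mathbb E_x|R_{xa}|^2|x\cdot y|^2\le C\psi^2|y|^2,$$
and the same holds for $\bar f$. Moreover
$$\mathbb E_aV_fV_f^*=\mathbb E_aV_{\bar f}V_{\bar f}^*=\Phi(|R|^2)/n\le C\,\Phi(\operatorname{Im}G_j)/r,$$
which has norm at most $CL^3\psi^2/r$.

By (7), the martingale part of $\Phi(G_j)$ therefore has increments $O(\psi^2)$ and predictable variation $O(L^3\psi^4\log n)$. By Freedman's inequality it is $O(L^{11/4}\psi^2)$.

By (8) and Cauchy–Schwarz, the drift per step is at most $C(\psi/r+r^{-2})L^3\psi^2$. Its sum is $o(\psi^2)$. So the second bound in (11) holds at $j^*$.

**(b) Fourth moments.** For $u\in\mathcal V_k$ put $g(x)=(G_j)_{ux}$ and $Z_j=\mathbb E_x|g|^4$. We claim that
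$$Z_k\le CL\Psi^2/r_k.\tag{13}$$
Initially $Z_{j_0}\le C\eta_0^2/r_{j_0}$, by the pointwise bound on $g$ and the Ward identity.

By (7), the increment of $g$ is $h_1+h_2$, where
$$h_1(x)=-\beta R_{ua}R_{ax},\qquad h_2(x)=\tfrac bn(G_jR)_{ux}.$$
With $f=|g|^2\bar g$,
$$Z_{j+1}-Z_j\le4\operatorname{Re}\mathbb E_xf(h_1+h_2)+C\sum_{i=1,2}\mathbb E_x\big(|g|^2|h_i|^2+|h_i|^4\big).$$

*The linear term.* We have $\|f\|_2\le C\psi^2r^{-1/2}$. Put $\varphi(a)=\mathbb E_xf(x)R_{xa}$. Then $|\varphi|\le C\psi^2/r$. The operator with kernel $R_{xa}$ has norm $\|R\|/n\le C/r$, so $\|\varphi\|_2\le C\psi^2r^{-3/2}$.

The random part of the linear term is $-\beta R_{ua}\varphi(a)$. It is $O(\psi^3/r)$ and has conditional variance $O(\psi^6/r^3)$. By (8), the conditional mean of the whole linear term is at most
$$C\psi r^{-1/2}\|\varphi\|_2+Cr^{-5/2}\|f\|_2\le C\psi^3/r^2.$$

*The terms with $h_2$.* Since $|h_2|\le C/r$ and $\|h_2\|_2^2\le Cr^{-3}$, these are $O(r^{-3})$.

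*The terms with $h_1$.* These are nonnegative and $O(\psi^4/r)$. Their conditional mean is at most $C\langle\gamma_1,\Gamma\gamma_2\rangle+C\psi^4/r^2$, where $\gamma_1=|g|^2$ and $\gamma_2(a)=|R_{ua}|^2$.

Both $\gamma_i$ have mean $O(1/r)$ and satisfy $\|\gamma_i\|_2^2\le C\psi^2/r$. Also $\|\Gamma1\|_\infty\le C/r$. Separating the means and using (12),
$$\langle\gamma_1,\Gamma\gamma_2\rangle\le Cr^{-3}+C\psi^3/r^2\le C\Psi^2/r^2 .$$
So these terms have conditional mean $O(\Psi^2/r^2)$ and conditional variance $O(\psi^4\Psi^2/r^3)$.

Summing over $j$ and applying Freedman's inequality proves (13).

The martingale in (10) therefore has predictable variation $O(L\Psi^2\log n)$, and so it is $O(L^2\Psi)$.

**(c) The drift.** Put $e_j(a)=(G_j-M)_{aa}$. Then $\beta-b=-b^2e_j(a)+O(\Psi)$. Summing (10) gives, for $u,v\in\mathcal V_k$,
$$(G_k-M)_{uv}=b^2\sum_{j=j_0}^{k-1}\mathbb E_a\big[e_j(a)R_{ua}R_{av}\big]+O(L^2\Psi).\tag{14}$$
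For $u=v\in\mathcal X_k$ this reads $e_k=b^2\sum_j\mathcal T_je_j+O(L^2\Psi)$.

By (9), $\|\mathcal T_j\|_{\infty\to\infty}\le C/r_j\le C/(k-j)$. Cauchy's estimate on the disc around $z_j$, together with (11), gives
$$(\mathcal T_j1)(x)=n^{-1}\partial_z\big(G_j(z)-M\big)_{xx}\big|_{z=z_j}+O(r_j^{-2})=O\big(\psi/(k-j)\big).$$
The kernel of $\mathcal T_j$ is symmetric, so with (12) we get $\|\mathcal T_j\|_{2\to2}\le C\psi/(k-j)$. By Riesz–Thorin interpolation,
$$\|\mathcal T_j\|_{q\to q}\le C\psi^{2/q}/(k-j)\qquad(q\ge2).$$

Fix $q$. Let $U$ be the supremum of $\|e_k\|_{L^q(\mathcal X_k)}$ over $j_0\le k\le j^*$ and $z\in\mathcal D_k$. Then
$$U\le CL^2\Psi+C\psi^{2/q}(\log n)\,U,$$
so $U\le CL^2\Psi$. For $q$ large this gives $\max|e_k|\le N^{1/q}U\le n^{\vartheta/2}\Psi$.

Inserting this into (14) and using (9), we get $|(G_k-M)_{uv}|\le Cn^{\vartheta/2}\Psi\log n<\psi$. So the first bound in (11) also holds at $j^*$. ∎

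## 4. Samples look Gaussian at the microscopic scale

We return to the original probability space, and $M,m,b$ are again the values at $\omega_0$. Put $n_0=n-\lfloor\sqrt n/2\rfloor$.

A *probe* is a random vector $v$, with a constant $\chi$, of one of three kinds.

- **Fresh:** $v$ is an independent copy of $a$, and $\chi=m$.
- **In-sample:** $v=a_\iota$ with $\iota$ uniform on $\{1,\dots,n_0\}$, and $\chi=1-b$.
- **Gaussian:** $v\sim N(0,D/n)$ is independent of the sample, with $D$ deterministic and $0\le D\le CI$, and $\chi=n^{-1}\operatorname{tr}DM$.

Write $\chi=\theta+\mathrm i\sigma\alpha$ with $\theta,\sigma$ real. Then $\sigma=1$ for the fresh probe and $\sigma=|b|^2$ for the in-sample probe. The *partner* of a probe is the Gaussian probe with $D=\sigma I$, which has the same $\sigma$.

Fix a probe. Let $\nu$ be the conditional law of $(v,\theta)$ given the sample, minus the law of $(v,\theta)$ for its partner. This signed measure has total mass zero and depends only on $a_1,\dots,a_{n_0}$. At a time $j\ge n_0$ put
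$$\ell_z=G_j(z)_{vv}-\theta .$$

**Proposition 5.** Let $j\in\{n-1,n\}$, and fix $l$ and $p$.

(i) If $nz_1,\dots,nz_l$ lie in a fixed compact subset of $\mathbb C\setminus\mathbb R$, then
$$\mathbb E\Big|\int\ell_{z_1}\cdots\ell_{z_l}\,d\nu\Big|^2\prec n^{-\kappa/2}.$$

(ii) With the supremum taken over real unit vectors $y$ such that $|K_jy|\le(\log n)/n$,
$$\mathbb E\sup_y\Big|\int(\sqrt n\,v\cdot y)^p\,d\nu\Big|^2\prec n^{-\kappa/2}.$$

Theorem 3 follows from (ii) with $y=\Sigma^{1/2}w$. For the in-sample statement, exchangeability allows any set of $n_0$ indices in place of $\{1,\dots,n_0\}$, and we average over these sets.

We now prove the proposition.

### Step 1. Input from the local law

Let $v,v'$ be conditionally independent given the sample, each distributed as the probe or as its partner. For $|z|\le c_0$ and $|\operatorname{Im}z|\ge n^{-1+\epsilon}$,
$$\ell_z=\pm\mathrm i\sigma\alpha+O_\prec(\Psi+|z|),\qquad G_j(z)_{vv'}\prec\Psi+\mathbf 1_{\iota=\iota'},\qquad v\cdot v'\prec n^{-\kappa}+\mathbf 1_{\iota=\iota'}.\tag{15}$$
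The sign is that of $\operatorname{Im}z$. The indicator occurs only for two in-sample probes, and its mean is $1/n_0$.

For probes independent of the sample, (15) follows from Proposition 4 and (4). For in-sample probes, let $G^{(\iota)}$ be the resolvent with $a_\iota$ removed. Then
$$Ga_\iota=\frac{G^{(\iota)}a_\iota}{1+G^{(\iota)}_{a_\iota a_\iota}}.$$
Use this once or twice, and apply Proposition 4 with $J=j-1$ or $J=j-2$. The denominators are close to $1+m_{\omega_1(z)}$ or its conjugate, so they are bounded away from zero.

### Step 2. A closed family of quantities

Fix $p$. For a list $\mathbf z$ of $l\le p/2$ parameters, define a tensor of order $k=p-2l$ by
$$\Theta_{\mathbf z}=\int\ell_{z_1}\cdots\ell_{z_l}\,v^{\otimes k}\,d\nu .$$
A *diagram* at time $j$ is a quantity
$$F_j=\iint\prod_{t=1}^l\ell_{z_t}(v)\,\ell_{z'_t}(v')\prod_{t=1}^kG_j(z''_t)_{vv'}\;d\nu\,d\nu .$$
We call its $p$ factors *edges*. The factors $\ell$ are *loops*, and the others are *cross edges*.

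Fix a small $\epsilon\in(0,\kappa/2)$, and put
$$r_0=\lfloor n^\kappa\rfloor,\qquad r_*=n^\epsilon,\qquad\mu=r_*^{-1/3}.$$
Let $C_0$ be a large constant. A time $j$ and a parameter $z$ are *of level $h$* if
$$n-1-hr_0\le j\le n,\qquad n|\operatorname{Re}z|\le C_0^hr_0,\qquad C_0^{-h}r_*\le n|\operatorname{Im}z|\le C_0^hr_0 .$$
Only boundedly many levels will be used. Define
$$\mathcal N_h=r_0^{-1/2}+\sup\mu^{2l}|\mathbb EF_j|,$$
where the supremum is over all $l\le p/2$ and all times and parameters of level $h$. By (15), $\mathcal N_h\prec1$. We shall prove that
$$\mathcal N_h\prec r_0^{-1/2}+\mu\,\mathcal N_{h+1}.\tag{16}$$
Iterating this a bounded number of times gives $\mathcal N_0\prec r_0^{-1/2}$.

For a parameter $\zeta$ put
$$W_\zeta=I+\sum_{t\ge0:\,2^t|\operatorname{Im}\zeta|\le c_0/2}\operatorname{Im}G_j\big(\operatorname{Re}\zeta+\mathrm i2^t|\operatorname{Im}\zeta|\big).$$
By (5), $|G_j(\zeta)|\le CW_\zeta$. Let $W$ be a sum of boundedly many $W_\zeta$. For a tensor $\Theta$ of order $k$ write $\|\Theta\|_W^2=\langle\Theta,W^{\otimes k}\Theta\rangle$.

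If the time, the parameters in $W$, and the $l$ parameters in $\mathbf z$ are all of level $h$, then
$$\mathbb E\|\Theta_{\mathbf z}\|_W^2\prec\mu^{-2l}\mathcal N_h.\tag{17}$$
To see this, expand $W^{\otimes k}$ into $O(\log^pn)$ terms. If a term has a cross edge carrying $I$, or a resolvent with $|\operatorname{Im}z|>r_0/n$, then its expectation is $O_\prec(r_0^{-1/2})$ by (15). Every other term is a diagram of level $h$.

### Step 3. Proof of (16)

Take a diagram of level $h$ at time $j$, with parameters $z_e$ indexed by its edges. Put $b_e=b$ if $\operatorname{Im}z_e>0$, and $b_e=\bar b$ otherwise. For $j-r_0\le i\le j$ let
$$z_e^{(i)}=z_e-(j-i)b_e/n .$$

At time $i=j-r_0$ all parameters have imaginary part of order $r_0/n$. By (15), the integrand is then a constant up to $O_\prec(r_0^{-1/2}+\mathbf 1_{\iota=\iota'})$. Since $\nu$ has mass zero, $\mathbb EF_i(\mathbf z^{(i)})\prec r_0^{-1/2}$.

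Consider the step from $i$ to $i+1$, and put $r=r_*+j-i$. It suffices to show that
$$\mu^{2l}\big|\mathbb EF_{i+1}(\mathbf z^{(i+1)})-\mathbb EF_i(\mathbf z^{(i)})\big|\prec\frac\mu r\,\mathcal N_{h+1},\tag{18}$$
because the sum of $1/r$ over the steps is $O(\log n)$.

Write $a=a_{i+1}$, which is independent of $\nu$ and $K_i$. Put $R_e=G_i(z_e^{(i+1)})$ and $\beta_e=(1+(R_e)_{aa})^{-1}$. By (15), $\beta_e-b_e\prec r^{-1/2}$.

For a set $S$ of edges, let $F^S$ be obtained from $F_i(\mathbf z^{(i+1)})$ by replacing each $e\in S$ by $(R_e)_{ua}(R_e)_{au'}$, where $u,u'\in\{v,v'\}$ are its endpoints. The Sherman–Morrison formula gives
$$F_{i+1}(\mathbf z^{(i+1)})=\sum_SF^S\prod_{e\in S}(-\beta_e).$$

Next, $n^{-1}\partial_{z_e}F_i=\mathbb E_aF^{\{e\}}$. The function $\mathbb EF_i$ is holomorphic and bounded by $\mu^{-2l}\mathcal N_{h+1}$ on a polydisc of radius $cr/n$ around $\mathbf z^{(i+1)}$. Taylor's formula therefore shows that the difference in (18) equals
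$$\sum_{S\ne\emptyset}(-1)^{|S|}\,\mathbb E[c_SF^S]+O\big(r^{-2}\mu^{-2l}\mathcal N_{h+1}\big).$$
Here $c_{\{e\}}=\beta_e-b_e\prec r^{-1/2}$, and $c_S=\prod_{e\in S}\beta_e\prec1$ for $|S|\ge2$.

Let $W=\sum_eW_{z_e^{(i+1)}}$, taken at time $i$, and let $a'$ be another independent copy of $a$. Proposition 4 and (15) give
$$\|W\|\le Cn/r,\qquad\|\Phi(W)\|\prec1/r,\qquad W_{aa'}\prec r^{-1/2}.\tag{19}$$

Suppose that $S$ consists of $l_1$ loops at $v$, $l_2$ loops at $v'$, and $k_0$ cross edges. Let $\Theta_1$ and $\Theta_2$ be the tensors built from the remaining loops at $v$ and at $v'$. For $t=1,2$, the edges of $S$ contract $\Theta_t$ with $d_t=2l_t+k_0$ vectors of the form $R_ea$. Call the result $U_t$.

The remaining cross edges pair $U_1$ with $U_2$. We can write $R_e=W^{1/2}O_eW^{1/2}$ with $\|O_e\|\le C$. Hence, with $\tilde a=W^{1/2}a$,
$$|F^S|\le C\|U_1\|_W\|U_2\|_W,\qquad\mathbb E_a\|U_t\|_W^2\le C\|\Theta_t\|_W^2\,\big\|\mathbb E_a(\tilde a\tilde a^T)^{\otimes d_t}\big\|.\tag{20}$$
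The last operator norm is at most the Frobenius norm, which is $(\mathbb E_{a,a'}(W_{aa'})^{2d_t})^{1/2}\prec r^{-d_t/2}$. Since $d_1+d_2=2|S|$, (17) gives
$$\mu^{2l}\,\mathbb E|F^S|\prec\mu^{l_1+l_2}\,r^{-|S|/2}\,\mathcal N_{h+1}.$$

This is enough for (18) in three cases:

- $|S|\ge3$, because $r^{-1/2}\le\mu$;
- $|S|=2$ and $S$ contains a loop;
- $S$ is a single loop, because then $c_S\prec r^{-1/2}$.

Two cases remain.

*$S$ is one cross edge.* Here $d_1=d_2=1$, and the operator norm in (20) is $\|W\|/n\le C/r$. The contribution to the left side of (18) is $O_\prec(r^{-3/2}\mathcal N_{h+1})$.

*$S$ is two cross edges $e,f$.* By (6) and (19),
$$\mathbb E_a\|U_t-\mathbb E_aU_t\|_W^2\le C\|\Theta_t\|_W^2\,\|\mathcal K^{1/2}(W\otimes W)\mathcal K^{1/2}\|\prec r^{-2}\|\Theta_t\|_W^2 .$$
In the mean $\mathbb E_aU_t$, two factors $v$ are replaced by
$$\frac1n(R_eR_f)_{vv}=\frac{\ell_\zeta-\ell_{\zeta'}}{n(\zeta-\zeta')},\qquad\zeta=z_e^{(i+1)},\quad\zeta'=z_f^{(i+1)} .$$
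This is an integral of loops of level $h+1$ against a deterministic measure of total variation $O(1/r)$. That is immediate if $|\zeta-\zeta'|\ge|\operatorname{Im}\zeta|/4$. Otherwise it follows from Cauchy's formula on the circle of radius $|\operatorname{Im}\zeta|/2$ around $\zeta$.

So (17), with $l+1$ loops, gives $\mathbb E\|\mathbb E_aU_t\|_W^2\prec r^{-2}\mu^{-2l-2}\mathcal N_{h+1}$. The contribution to the left side of (18) is $O_\prec(\mu^{-2}r^{-2}\mathcal N_{h+1})$. This suffices, because $1/r\le\mu^3$.

This proves (18), and hence (16).

### Step 4. Conclusion

Put $z_*=\mathrm ir_*/n$ and $W=W_{z_*}$. By (17) and the bound on $\mathcal N_0$, every tensor $\Theta$ whose loops are at $z_*$ satisfies
$$\mathbb E\|\Theta\|_W^2\prec r_*^p\,n^{-\kappa/2}.$$

For (ii), use the tensor without loops. Since $W^{-1}\le C|K_j-z_*|$, we have $n(W^{-1})_{yy}\le Cr_*$. So the integral in (ii) is at most $Cr_*^{p/2}\|\Theta\|_W$ in absolute value.

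For (i), take $p=2l$ and write
$$\ell_z=\ell_{z_*}+X_{vv},\qquad X=(z-z_*)G_j(z)G_j(z_*).$$
Since $|G_j(z)|\le Cr_*|G_j(z_*)|$, Proposition 4 gives
$$\|W^{-1/2}XW^{-1/2}\|_F^2\le Cr_*^2|z_*|^2\operatorname{tr}|G_j(z_*)|^2\prec r_*^3 .$$
Expand the product in (i). Each term is a contraction of some $\Theta$ with matrices $X$, so Cauchy–Schwarz bounds its second moment by $O_\prec(r_*^{3p}n^{-\kappa/2})$.

Since $\epsilon$ is arbitrarily small, both claims follow. ∎

## 5. Proof of Theorem 1

### Step 1. Adding and removing one sample

Put $z=w/(n\alpha)$ and $\gamma=(1+\operatorname{Re}m)/\alpha$. Then $\gamma$ is bounded and $1/b=\alpha(\gamma+\mathrm i)$. Define
$$s_n(w)=\alpha^{-1}\big(n^{-1}\operatorname{tr}G_n(z)-\operatorname{Re}m\big).$$
This is a particle-generated Nevanlinna function with particles $n\alpha\lambda_i(K_n)$. Define $s_n^-$ in the same way from $K_{n-1}$. Comparison with $z_*$, as in the last step of Section 4, gives $s_n(w),s^-_n(w)\prec1$.

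Define two more Nevanlinna functions:
$$q_n(w)=\frac{1+G_{n-1}(z)_{a_na_n}}\alpha,\qquad t_n(w)=\alpha(1+\gamma^2)\big(G_n(z)_{a_na_n}-1\big).$$
The Sherman–Morrison formula and the matrix determinant lemma give
$$q_nt_n=-(1+\gamma^2),\qquad s_n=s_n^--q_n'/q_n.\tag{21}$$
In particular $|s_n-s_n^-|\le1/|\operatorname{Im}w|$.

For a particle-generated function $s$ with particles $y_i$, and independent standard normal variables $\xi_i$, put
$$\hat s(w)=s(w)+\sum_i\frac{\xi_i^2-1}{y_i-w}.$$

We now compute $\ell_z/(\sigma\alpha)$ for each probe.

- For the fresh probe at time $n-1$, with $v=a_n$, it equals $q_n-\gamma$.
- For the in-sample probe at time $n$, evaluated at $v=a_n$, it equals $t_n+\gamma$. Note that $(a_\iota,K_n)$ and $(a_n,K_n)$ have the same law.
- For their partners it has the conditional law of $\hat s_n^-$ and of $\hat s_n$, respectively.

Proposition 5(i) thus gives, for fixed nonreal $w_j$ and with errors $O(n^{-c})$ in $L^2$,
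$$\begin{aligned}\mathbb E\Big[\prod_j(q_n(w_j)-\gamma)\Bigm|K_{n-1}\Big]&\approx\mathbb E_\xi\prod_j\hat s_n^-(w_j),\\ \mathbb E\Big[\prod_j(t_n(w_j)+\gamma)\Bigm|K_n\Big]&\approx\mathbb E_\xi\prod_j\hat s_n(w_j).\end{aligned}\tag{22}$$

### Step 2. Moment bounds

Fix an integer $p$ and $w=\mathrm iY$ with $Y\ge1$. Evaluating at $w$, put
$$e_1=q_n-\gamma-s_n,\qquad e_2=t_n+\gamma-s_n,\qquad X=1+\|s_n\|_{2p}.$$
Since $\sum_i|y_i-w|^{-2}=\operatorname{Im}s_n/Y$, we have $\mathbb E_\xi|\hat s_n-s_n|^{2p}\le C_p(|s_n|/Y)^p$. The same holds for $s_n^-$.

Expand the $2p$-th powers and apply (22) at $w$ and $\bar w$. The coefficients are powers of $s_n,s_n^-\prec1$, so the errors remain $o(1)$. With $|s_n-s_n^-|\le1/Y$, this gives
$$\|e_1\|_{2p}+\|e_2\|_{2p}\le C_p(X/Y)^{1/2}+o(1).$$
The first identity in (21) can be written as
$$s_n^2+1=-e_1(s_n-\gamma)-e_2(s_n+\gamma)-e_1e_2 .$$
Taking $L^p$ norms gives $X^2\le C_pX^{3/2}$ for large $n$. Hence, uniformly in $Y\ge1$,
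$$\limsup_n\|s_n(\mathrm iY)\|_{2p}\le C_p,\qquad\limsup_n\|s_n(\mathrm iY)^2+1\|_p\le C_pY^{-1/2}.\tag{23}$$
The first bound then also holds for $s_n^-$, $q_n$ and $t_n$.

### Step 3. The limit

On any compact subset of $\mathbb C_+$, a Nevanlinna function $f$ and its derivatives are bounded by a constant times $|f(\mathrm i)|$. So the four functions are tight for locally uniform convergence, and their values have bounded moments of all orders.

Pass to a subsequence along which $\gamma$ converges and $(s_n^-,s_n,q_n,t_n)$ converges in law to $(s^-,s,q,t)$. The identities (21) persist. The representing measures converge vaguely, so $s^-$ and $s$ are particle-generated.

By the first bound in (23), the Nevanlinna representation of $s^-$ has no linear term. By the second, $s^-(\mathrm iY)\to\mathrm i$ in probability as $Y\to\infty$, so $s^-$ has infinitely many particles $y_i$. Put $g_i(w)=1/(y_i-w)$.

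For $l\ge2$, the conditional joint cumulant of $\hat s^-(w_1),\dots,\hat s^-(w_l)$ is
$$2^{l-1}(l-1)!\sum_i\prod_jg_i(w_j).$$
The sum is a divided difference of $s^-$, and the same formula holds for $s_n^-$. Divided differences are continuous under locally uniform convergence, so (22) passes to the limit.

Given $s^-$, the values of $\hat s^-$ have exponential moments, so their law is determined by their moments. We may therefore realize the limit so that
$$q=\gamma+s^-+\sum_i(\xi_i^2-1)g_i,\qquad\mathbb E[t(w)\mid s]=s(w)-\gamma,\tag{24}$$
where the $\xi_i$ are independent of $s^-$.

### Step 4. The loop equations

Fix nonreal $w,w_1,\dots,w_l$. Put $F=\prod_js(w_j)$ and $F_j=\prod_{k\ne j}s(w_k)$. Given $s^-$, the identities (21) express $t$ and $s$ as functions of $\xi$.

Let $\mathcal L=\sum_ig_i(w)\,\xi_i\,\partial_{\xi_i}$. Gaussian integration by parts gives
$$\mathbb E\big[(q(w)-\gamma-s^-(w))\,t(w)F\big]=\mathbb E\big[\mathcal L(t(w)F)\big].\tag{25}$$

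To justify this, note that $\operatorname{Im}q=\sum_i\xi_i^2\operatorname{Im}g_i$ has infinitely many nonzero terms. So, as a function of a single $\xi_i$, the product $t(w)F$ is bounded and rational without real poles, and we may integrate by parts in $\xi_i$. On the left, the sum over $i$ converges in conditional $L^2$. On the right it is dominated by $\sum_i\xi_i^2|g_i(w)|^2=\operatorname{Im}q(w)/\operatorname{Im}w$ times a polynomial in the moduli of values of $s,t,q'$. This bound is integrable.

For nonreal $\zeta$ we have $\mathcal Lq(\zeta)=2(q(w)-q(\zeta))/(w-\zeta)$. By (21) this gives
$$\mathcal Lt(w)=2t'(w),\qquad t(w)\,\mathcal Ls(\zeta)=2\,\partial_\zeta\frac{t(w)-t(\zeta)}{w-\zeta}.$$
Also by (21),
$$(q-\gamma-s^-)\,t=-(1+\gamma^2)-(\gamma+s)t+t'.$$
So (25) becomes
$$\mathbb E\Big[\big(1+\gamma^2+(\gamma+s(w))t(w)+t'(w)\big)F+2\sum_jF_j\,\partial_{w_j}\frac{t(w)-t(w_j)}{w-w_j}\Big]=0 .$$

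This expression is affine in $t$, with coefficients that are functions of $s$. By (24) we may replace $t$ by $s-\gamma$. The result is exactly (3).

By the theorem of Bourgade and Huang, the particles of $s$ form a $\mathrm{Sine}_1$ process. This holds for every subsequential limit, so
$$\sum_i\delta_{n\alpha\lambda_i(K_n)}\ \Longrightarrow\ \mathrm{Sine}_1 .$$

### Step 5. From $K_n$ to $H$

Use the Gaussian probe with $D=\Sigma^{-1}$. Its constant $\sigma\in[\tau,\tau^{-1}]$ satisfies
$$n\alpha\sigma=\operatorname{Im}\operatorname{tr}\Sigma^{-1}M=\pi d\varrho .$$
Let $P$ be the spectral projection of $K_n$ onto $\{|\lambda|\le(\log n)/n\}$. Proposition 5(ii) with $p=2$ gives $\|P(D-\sigma I)P\|\to0$ in probability. So for fixed $\epsilon\in(0,1)$, with probability tending to one,
$$\pm(D-\sigma I)\le2\epsilon I+C\epsilon^{-1}(I-P).$$

By Sylvester's law of inertia, the number of eigenvalues of $H$ below $E+u/n$ equals the number of negative eigenvalues of $K_n-uD/n$. Fix $R$ and let $|u|\le R$. For large $n$, this number lies between the numbers of eigenvalues of $K_n$ below $(\sigma u-2\epsilon R)/n$ and below $(\sigma u+2\epsilon R)/n$. Indeed, the term with $I-P$ commutes with $K_n$ and has size $O(1/n)$, so it changes no signs outside the window.

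Thus $n\sigma(\lambda_i(H)-E)-n\lambda_i(K_n)\to0$ in probability, uniformly on bounded windows. This proves the convergence in distribution.

Finally, $D\le\tau^{-1}I$ and the same inertia argument show that the number of eigenvalues of $H$ within $R/n$ of $E$ is at most $C_R\operatorname{Im}s_n(\mathrm i)$. By (23) all its moments are bounded. So the correlation measures converge as well. ∎

## 6. Verification of the examples

It suffices to check (Q) for $0\le X\le I$.

**(b)** Let $x,x'$ be independent and isotropic, of dimensions $d_1,d_2$. Given $x'$, the form $(x\otimes x')^TX(x\otimes x')$ is a quadratic form in $x$ whose matrix has norm at most $|x'|^2$. So it is within $C_pd_1^{1-\delta}d_2$ of its conditional mean in $L^p$.

That mean is a quadratic form in $x'$. Its matrix is a partial trace of $X$, of norm at most $d_1$. So it is within $C_pd_1d_2^{1-\delta}$ of $\operatorname{tr}X$. Now use induction on the number of factors.

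**(c)** Let $x=(\prod_{i\in S}\zeta_i)_{|S|=l}$ for independent signs $\zeta_1,\dots,\zeta_q$. Let $P_i$ project onto the coordinates $S$ that contain $i$. Then $|P_ix|^2=ld/q$ and $\sum_iP_i=lI$.

Flipping $\zeta_i$ changes $x^TXx$ by at most $4|P_ix||P_iXx|+4|P_ix|^2$. The Efron–Stein inequality gives $\operatorname{Var}(x^TXx)\le C_ld^2/q$. Hypercontractivity then gives (Q) with $\delta=1/(2l)$.

**(d)** Here $\Sigma=p_*(T+S)$ lies between $\tau^2I$ and $2\tau^{-1}I$, and $\|p_*S\|\le\tau^{-1}$.

Given $y$, the map $\varepsilon\mapsto|X^{1/2}x|$ is convex and Lipschitz with constant $\Lambda=p_*^{-1/2}\max_i|y_i|$. Also $\mathbb E_\varepsilon|x|^2\le|y|^2$. Talagrand's convex concentration inequality gives
$$\|x^TXx-\mathbb E_\varepsilon x^TXx\|_p\le C_p\big\|\Lambda|y|+\Lambda^2\big\|_p\le C_pn^{1-\tau/3}.$$
Finally, $\mathbb E_\varepsilon x^TXx=y^TX'y$, where
$$X'=p_*X+\operatorname{diag}\big(p_*(p_i^{-1}-1)X_{ii}\big)$$
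has norm at most $2$. Condition (Q) for $y$ completes the proof. ∎
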